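\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Commutative and non-commutative Zeta isomorphisms]{On the passage from commutative to non-commutative Zeta isomorphisms at every prime}
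\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we show that a multiplicative function on Galois representations with commutative coefficients is given, on all $p$-adic lattices, by a unit of the completed group ring. We deduce that the conjecture of Fukaya and Kato on non-commutative Zeta isomorphisms is equivalent to its commutative case, and we prove a local analogue. The prime $p=2$, at which the real places intervene, is included. Kato's commutative conjecture therefore implies the equivariant Tamagawa number conjecture for integral group rings, and with it Chinburg's third conjecture.
\end{abstract}

\subjclass[2020]{Primary 11G40; Secondary 11R23, 11F80, 19B28}
\maketitle

\section{Introduction}

The integral theory of special values of $L$-functions is governed by two general conjectures.

The first is due to Kato \cite{Ka}. It attaches a `Zeta isomorphism' to each $p$-adic Galois representation over a commutative ring, compatibly with exact sequences, with change of rings and with the leading terms of motivic $L$-functions.

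The second is due to Fukaya and Kato \cite{FK}, and makes the same prediction for rings that need not be commutative. It implies the equivariant Tamagawa number conjecture of Burns and Flach \cite{BF} and the main conjecture of Huber and Kings \cite{HK}. Together with its local analogue it underlies the main conjecture of \cite{CFKSV}, and these two statements are the hypotheses under which Burns and Venjakob \cite{BV} compute the leading terms of non-commutative $p$-adic $L$-functions.

The second conjecture looks much stronger than the first. The $K_1$-group of a non-commutative Iwasawa algebra is described by units of commutative Iwasawa algebras which satisfy intricate congruences \cite{Ka2}, and these congruences have had to be checked anew in each situation. This was done by Ritter and Weiss \cite{RW} and by Kakde \cite{Kak} for totally real fields, and by Kakde \cite{Kak2} for local constants away from $p$.

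Our purpose is to prove that the two conjectures are equivalent for every prime $p$ (Theorem \ref{global}), and to do the same for local epsilon isomorphisms (Theorem \ref{local}). We do not prove either conjecture. What we prove is an unconditional statement about Galois groups (Theorem \ref{main}): any rule which attaches a unit to each Galois representation over a finite commutative ring, multiplicatively and compatibly with base change, agrees on all lattices with the determinant of a single element of the completed group ring.

Particular attention is paid to $p=2$. This prime is excluded in \cite{BV}, but it is needed for any statement over $\Z$, and it is the prime at which symplectic root numbers enter Galois module theory. At this prime the Galois group of $\Q$ has infinite cohomological dimension. We deal with this by working with representations that are free over the decomposition groups of the real places.

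The proof has two parts. To treat Artin representations we use the integral logarithm of Oliver and Taylor, as in the works cited above. In place of congruences we show that traces of suitable families separate conjugacy classes modulo $p$. These families come from Kummer theory, used in the manner of \cite{EQ}, and their parameter rings are familiar from the study of tame Langlands parameters \cite{He}. To pass to arbitrary representations we show that they can be deformed without obstruction once certain monomial representations have been added in the Grothendieck group, and that the function in question is constant along such deformations. This step borrows from the deformation theory of sheaves on surfaces \cite{Ar} and from the notion of strong shift equivalence \cite{Wi}.

The article is arranged as follows. In \S2 we introduce `unit systems' and collect some facts on Galois cohomology. In \S3 we study traces and in \S4 deformations. In \S5 we combine these results to describe unit systems, and in \S6 we apply this description to Zeta isomorphisms and epsilon isomorphisms.

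Our notation for determinant functors and motives is that of \cite{BV,Ve}. Numbered references to \cite{BV} are to the preprint of November 2005.

\section{Preliminaries}

\subsection{Unit systems}
We fix a prime $p$. We write $\OO$ for the ring of integers of a finite extension of $\Q_p$ in $\overline\Q_p$, and $k$ for its residue field. A \emph{coefficient ring} is a commutative local $\OO$-algebra $R$ of finite cardinality. An \emph{$R$-representation} of a profinite group $\G$ is a free $R$-module of finite rank with a continuous action of $\G$. We write $K(R)$ for the Grothendieck group of $R$-representations with respect to short exact sequences.

\begin{defn}
A \emph{unit system} for $\G$ over $\OO$ is a collection of homomorphisms $u:K(R)\to R^\times$, one for each coefficient ring $R$, which commute with homomorphisms of $\OO$-algebras.
\end{defn}

Each $x\in\OO[[\G]]^\times$ defines a unit system $\Det(x):T\mapsto\det(x\mid T)$. If $U$ is open in $\G$, then $u_U:=u\circ\Ind_U^\G$ is a unit system for $U$.

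Using limits and products, we extend unit systems to complete noetherian semi-local $\OO$-algebras with finite residue fields. In particular they are defined on \emph{lattices}, by which we mean representations over the ring of integers of a finite extension of $\mathrm{Frac}(\OO)$. An \emph{Artin lattice} is a lattice with finite image.

\begin{lem}\label{lattice}
Let $u$ be a unit system.
\begin{itemize}
\item[(i)] If $T$ is a lattice, and either $T$ is Artin or $\G$ is pro-$p$, then $u(T)$ depends only on the character of $T$.
\item[(ii)] If $u$ is trivial on Artin lattices, then each $u_U$ is trivial on all representations of rank one.
\end{itemize}
\end{lem}

\begin{proof}
For a finite group $G$ the Grothendieck group of $\OO[G]$-lattices is that of $\mathrm{Frac}(\OO)[G]$-modules, by a theorem of Swan \cite[\S39]{CR}. If $\G$ is pro-$p$, it suffices to compare lattices $T'\subset T$ with $T/T'=k$. In that case $T\times_k\OO$ is an extension of $\OO$ by $T'$ and also of $T$ by $\OO$. This proves (i).

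Each representation of $U$ of rank one over a coefficient ring is a base change of the tautological representation over $\OO[A]$, for a finite abelian quotient $A$ of $U$. An element of $\OO[A]$ is determined by its values at characters, and this proves (ii).
\end{proof}

\subsection{Complexes}\label{complexes}
Let $P$ be a pro-$p$ group and $R$ a coefficient ring. Every projective profinite $R[[P]]$-module is a product of copies of $R[[P]]$. We write $\mathcal C(R)$ for the category of bounded above complexes of such modules whose reduction modulo the maximal ideal of $R$ has finite total cohomology. We identify a representation $T$ with a projective resolution of it, and recall that $\Ext^i(T,M)=H^i(P,\Hom_R(T,M))$ for each finite module $M$.

The $\Ext$-groups between finite modules are the direct limits of those computed over the rings $R[P/N]$, with $N$ open and normal. Hence, if $N$ is small enough, any given $X$ in $\mathcal C(R)$ is isomorphic in the derived category to a bounded complex of finite $R[P/N]$-modules. This complex has finite Tor-dimension over $R$. By truncating a free resolution we can therefore replace it by a complex
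\begin{equation}\label{model}
0\to T\to Y_r\to\dots\to Y_0\to0
\end{equation}
in which $T$ is a representation and the $Y_i$ are free $R[P/N]$-modules of finite rank. By Schanuel's lemma the Euler characteristic $[X]\in K(R)$ of \eqref{model} is well defined. It is additive on exact triangles and commutes with base change. We set $u(X):=u([X])$.

\subsection{Pro-$p$ Galois groups}\label{galois}
From now until the end of \S\ref{prop-case}, $L$ is either a number field or a finite extension of some $\Q_\ell$, and $P$ is the Galois group of its maximal pro-$p$ extension. We write $\kappa:P\to1+p\Z_p$ for the pro-$p$ part of the cyclotomic character.

If $p=2$ we let $\Sigma$ be the set of real places of $L$, and otherwise we set $\Sigma=\emptyset$. We fix a decomposition group $C_v\subset P$ for each $v\in\Sigma$.

\begin{lem}\label{facts}\
\begin{itemize}
\item[(i)] $H^2(U,\Q_p/\Z_p)=0$ for each closed subgroup $U$ of $P$.
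\item[(ii)] If $U$ is open, then each homomorphism $U\to\F_p$ is the reduction of a continuous cocycle $U\to\Z_p(\kappa)$.
\item[(iii)] For each discrete $p$-primary $P$-module $M$, the restriction map from $H^i(P,M)$ to $\bigoplus_{v\in\Sigma}H^i(C_v,M)$ is surjective if $i\in\{1,2\}$ and bijective if $i\ge3$.
\item[(iv)] For each $v\in\Sigma$ there is a retraction $\eta_v:P\to C_v$ which is trivial on $C_w$ for all $w\ne v$.
\item[(v)] Let $g\ne1$. Either the centraliser of $g$ is isomorphic to $\Z_p$, or it is generated by $g$ and conjugate to some $C_v$.
\end{itemize}
\end{lem}

\begin{proof}
An algebraic extension of $L$ which contains the cyclotomic $\Z_p$-extension, and which has no real place if $p=2$, has $p$-cohomological dimension at most one \cite[II, \S3.3]{Se3}. Applied to the maximal pro-$p$ extension, this shows that the groups in (i)--(iii) are Galois cohomology groups.

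Claim (i) is then a theorem of Tate \cite[\S6]{Se1}. Claim (ii) follows from Kummer theory over the extension generated by $\mu_p$, whose degree is prime to $p$. Claim (iii) is contained in \cite[\S8.6, \S9.2]{NSW}, and (iv) follows from weak approximation.

For elements of finite order, (v) is the theory of Artin and Schreier. It follows that the centraliser $Z$ of an element $g$ of infinite order is torsion-free. By (i), $Z$ does not contain $\Z_p^2$, so $g$ and any other element of $Z$ generate a procyclic group. Hence $Z$ acts either faithfully or trivially on the cyclotomic $\Z_p$-extension. In the second case $Z$ is a free pro-$p$ group with non-trivial centre. In both cases $Z\cong\Z_p$.
\end{proof}

We write $H^2_+(M)$ for the kernel of the map in (iii) with $i=2$. By (iii), this is the second cohomology group of $P$ relative to the subgroups $C_v$, and the third such group vanishes. The functor $H^2_+$ is therefore right exact.

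\begin{defn}
An $R$-representation is \emph{free at infinity} if it is a free $R[C_v]$-module for each $v\in\Sigma$. We write $K^f(R)$ for the subgroup of $K(R)$ generated by such representations. A representation is \emph{regular} if it is a direct sum of modules $R[P/N]$ with each $N$ open, normal and torsion-free.
\end{defn}

Regular representations are free at infinity. If $T$ is free at infinity, then $\Ext^i(T,-)=0$ for $i\ge3$ by Lemma \ref{facts}(iii), so $T$ has a projective resolution of length two.

\begin{lem}\label{free}\
\begin{itemize}
\item[(i)] Each element of $K^f(R)$ has the form $[T]-[Y]$ with $T$ free at infinity and $Y$ regular.
\item[(ii)] If $X\in\mathcal C(R)$ has finite Tor-dimension over each $R[C_v]$, then $[X]\in K^f(R)$.
\item[(iii)] If $T$ and $Z$ have isomorphic restrictions to each $C_v$, then $[T]-[Z]\in K^f(R)$.
\end{itemize}
\end{lem}

\begin{proof}
If $T$ is free at infinity, then so is the kernel of a surjection from a regular representation to $T$. This gives (i).

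In (ii) we choose \eqref{model} with $N$ torsion-free. Its first term then has finite projective dimension over the artinian local ring $R[C_v]$, and so is free.

For (iii) we use the isomorphism $\Ext^4(Z,T)\cong\bigoplus_v\hat H^0(C_v,\Hom_R(Z,T))$ given by Lemma \ref{facts}(iii) and periodicity. The given isomorphisms thus define a morphism $Z\to T[4]$. Its cone is perfect over each $R[C_v]$, and (ii) applies.
\end{proof}

\section{Traces in families}

In this section $\OO=W$ is unramified over $\Z_p$.

\begin{defn}
Let $Q$ be a pro-$p$ group with a character $\kappa:Q\to1+p\Z_p$. A \emph{family} is a representation $T$ of $Q$ over a reduced commutative $W$-algebra $R$, finite and free over $W$, such that every composition factor of every specialisation of $T$ to $\overline\Q_p$ has the form $\rho\otimes\kappa^i$, with $\rho$ of finite image and $i\ge0$.

We write $\FF(Q)$ for the $W$-module generated by the functions $g\mapsto\lambda(\tr(g\mid T))$, with $T$ a family and $\lambda\in\Hom_W(R,W)$. Two elements of $Q$ are \emph{separated} if their traces on some family are different modulo $pR$.
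\end{defn}

Families are preserved by exterior powers, by induction and by tensor products over $W$. In particular $\FF(Q)$ is a ring. Hence, if any two non-conjugate elements are separated, then every locally constant class function $Q\to k$ is the reduction of an element of $\FF(Q)$. We shall often use the congruence $\tr(g^p)\equiv\tr(g)^p$ modulo $p$.

\subsection{The affine group}
We fix $m\ge2$ and set $\Gamma:=1+p^m\Z_p$ and $D:=\Z_p\rtimes\Gamma$, with $\kappa(b,\gamma)=\gamma$. One has $(b,\gamma)^p=(b(1+\gamma+\dots+\gamma^{p-1}),\gamma^p)$, and the sum occurring here is $p$ times a unit. Thus the $p$-th power map on $D$ is injective, and its image consists of the pairs with $b\in p\Z_p$ and $\gamma\in\Gamma^p$.

We put $X=1+y$ and let $(b,\gamma)$ act on $R[[y]]$ by $w(X)\mapsto X^bw(X^\gamma)$. We set $q:=1+p^m$ and $\sigma:=(0,q)$. A distinguished polynomial $f\in R[y]$ is \emph{stable} if $\sigma$ preserves the ideal $(f)$. In that case $T_f:=R[[y]]/(f)$ is a representation of $D$.

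\begin{lem}\label{flat}
If $f$ is a stable polynomial over a coefficient ring, then $T_f$ is a base change of a family.
\end{lem}

\begin{proof}
By Weierstrass preparation, the universal stable polynomial $f$ of degree $n$ is defined over a quotient $R_n$ of $W[[a_1,\dots,a_n]]$ by $n$ equations. At any point of $R_n$ the roots of $f$, regarded as values of $X$, form a finite set of principal units that is preserved by $X\mapsto X^q$. They are therefore roots of unity of $p$-power order. It follows that $R_n/p$ is artinian, so $R_n$ is a complete intersection which is finite and free over $W$.

A tangent vector at a point of characteristic zero is a $\sigma$-invariant system of polar parts at these roots of unity. Some power $\sigma^j$ fixes all the roots, and it multiplies the leading coefficient of a pole of order $i$ by $q^{-ij}\ne1$. So the tangent space vanishes, and $R_n$ is reduced.

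Finally, we filter a specialisation of $T_f$ by the powers of $\log X$. The $i$-th graded piece is the twist by $\kappa^i$ of a representation of finite image.
\end{proof}

\begin{lem}\label{arc}
Let $a$ be an integer prime to $p$ with $0<a<p^m$, and let $n\ge2$. There is a stable polynomial $f$ over $\F_p[s]/(s^n)$ such that
\[
\tr((b,\gamma)\mid T_f)-\tr((b',\gamma)\mid T_f)\equiv as \pmod{s^2}
\]
for all $\gamma\in\Gamma$ and all $b,b'\in\Z_p$ with $b\equiv a\not\equiv b'$ modulo $p^m$.
\end{lem}

\begin{proof}
For $n=2$ we take $f_2:=X^{p^m}-1-sX^{p^m-a}$. In $T_{f_2}$ one has $X^{p^m}=1+sX^{-a}$, which shows that $f_2$ is stable. For $0\le i<p^m$ write $b+\gamma i=r_i+p^mk_i$ with $0\le r_i<p^m$. Then
\[
(b,\gamma)X^i=X^{r_i}+sk_iX^{r_i-a},\qquad r_i\equiv b+i \pmod{p^m}.
\]
The first summands contribute $0$ or $p^m$ to the trace. The second contribute only if $b\equiv a$, and then give $s\sum_ik_i$. Since $\sum_ik_i=b+(\gamma-1)(p^m-1)/2\equiv a$ modulo $p$, the formula holds for $f_2$.

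The formula also holds for $y^jf_2$. Indeed, $(b,\gamma)$ acts on the kernel of $T_{y^jf_2}\to T_{f_2}$ by a triangular matrix whose diagonal does not depend on $b$. It therefore suffices to lift some $y^jf_2$ to a stable polynomial over $\F_p[s]/(s^n)$.

For $R=\F_p[s]/(s^n)$ we consider the group $(1+sR((y)))/(1+sR[[y]])$. Its elements are represented by the quotients $f/y^{\deg f}$ with $f$ distinguished, and such an element is fixed by $\sigma$ if and only if $f$ is stable. The map $\delta(f):=\det(X\mid R[[y]]/(f))$ is a homomorphism from this group to $1+sR$, and it satisfies $\delta(\sigma f)^q=\delta(f)$. So its kernel $\mathcal D_n$ is preserved by $\sigma$. Note that $\delta(f_2)=1$.

The reduction map $\mathcal D_{n+1}\to\mathcal D_n$ is surjective, with kernel
\[
V=\{h\in\F_p((y))/\F_p[[y]]:\ \mathrm{Res}(h\,dX/X)=0\}.
\]
The residue pairing identifies the dual of $V$ with $\F_p[[y]]/\F_p$, and $\sigma-1$ is injective on this space. For if $\sigma w-w$ is constant, then it is zero, as one sees by putting $y=0$. And an automorphism of $\F_p((y))$ of infinite order fixes no non-constant $w$, because $\F_p((y))$ is finite over $\F_p((w-w(0)))$. Hence $\sigma-1$ is surjective on $V$, and so $\mathcal D_{n+1}^\sigma\to\mathcal D_n^\sigma$ is surjective.
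\end{proof}

\begin{prop}\label{affine}
Any two non-conjugate elements $g$ and $h$ of $D$ are separated.
\end{prop}

\begin{proof}
If $\kappa(g)\ne\kappa(h)$, we use the tautological character over the group ring of a finite quotient of $\Gamma$.

Otherwise we write $g=z^{p^j}$ and $h=z'^{p^j}$ with $j$ maximal. Then $z=(b,\gamma)$ and $z'=(b',\gamma)$ are not conjugate, and one of them, say $z$, is not a $p$-th power. So either $b$ is a unit or $\gamma$ generates $\Gamma$. In the second case we can make $b$ a unit by applying an automorphism of $D$ of the form $(c,\gamma')\mapsto(c+(\gamma'-1)t,\gamma')$, with $t\in p^{-m}\Z_p$.

The conjugacy class of $z$ is now $(b+p^m\Z_p,\gamma)$, so $b'\not\equiv b$ modulo $p^m$. We apply Lemma \ref{arc} with $a\equiv b$ and $n>p^j$. On $T_f$ one then has $\tr(g)-\tr(h)=(\tr(z)-\tr(z'))^{p^j}\ne0$, and the result follows from Lemma \ref{flat}.
\end{proof}

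\subsection{The general case}

\begin{prop}\label{separate}
Any two non-conjugate elements of $P$ are separated.
\end{prop}

\begin{proof}
Set $P_1:=\kappa^{-1}(1+p^2\Z_p)$. This group is torsion-free and contains all $p$-th powers. Let $N\subset P_1$ be a proper open normal subgroup of $P$. Each cocycle $c:N\to\Z_p(\kappa)$ gives a homomorphism $(c,\kappa)$ from $N$ to $D=\Z_p\rtimes\Gamma$, where $\Gamma=\kappa(N)$. Let $Q_N$ be the image of $N$ under the product of all these homomorphisms. The $p$-th power map on $Q_N$ is injective, and $Q_N=A\rtimes\Gamma$, where $A$ is a product of copies of $\Z_p(\kappa)$.

The elements $(a,\gamma)$ and $(a',\gamma)$ of $Q_N$ are conjugate if and only if $a'\in\Gamma a+(\gamma-1)A$. We may choose coordinates on $A$ so that at most one coordinate of $a$ is non-zero, and this condition can then be tested on each coordinate. Hence Proposition \ref{affine} holds for $Q_N$.

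Now suppose that $g,h\in P$ are not separated, and set $M:=[P:N]$. Using exterior powers, we see that $g^M$ and $h^M$ have the same characteristic polynomial modulo $p$ on every family. We apply this to $\Ind_N^PT$, with $T$ a family for $Q_N$.

As $x$ runs over $P/N$, the elements $x^{-1}g^Mx$ meet distinct conjugacy classes $g_1,\dots,g_r$ of $Q_N$, each of them $p^a$ times for some $a$. We define $h_j$ and $p^b$ in the same way, and assume that $a\le b$. Then
\[
\prod_i\det(1-tg_i\mid T)^{p^a}\equiv\prod_j\det(1-th_j\mid T)^{p^b}\pmod p.
\]
Comparing coefficients of $t^{p^a}$, we find that $\sum_i\tr(g_i^{p^a})$ is congruent to $\sum_j\tr(h_j^{p^a})$ if $a=b$, and to zero if $a<b$. The classes $g_i^{p^a}$ are distinct, and $\FF(Q_N)$ reduces onto the locally constant class functions. Hence $a=b$ and $g_1^{p^a}=h_j^{p^a}$ for some $j$, and so $g_1=h_j$.

The set of $x\in P$ for which $(xgx^{-1})^M=h^M$ in $Q_N$ is therefore non-empty and closed. These sets decrease with $N$, because roots in $Q_N$ are unique. After replacing $g$ by a conjugate we may thus assume that $g^M=h^M$ in $Q_N$ for every $N$.

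Let $H$ be the closed subgroup generated by $g^p$ and $h^p$. If $U$ is open with $H\subset U\subset P_1$, and $c:U\to\Z_p(\kappa)$ is a cocycle, then $g^p$ and $h^p$ have the same image under $(c,\kappa)$, again by uniqueness of roots. By Lemma \ref{facts}(ii), each homomorphism $H\to\F_p$ comes from such a pair $(U,c)$. So $g^ph^{-p}$ lies in the Frattini subgroup of $H$, and $H$ is procyclic. If $H\ne1$, then some $(c,\kappa)$ is non-trivial on $H$, and it is injective on $H$ because its target is torsion-free. In all cases $g^p=h^p$.

If $g^p\ne1$, then $g$ and $h$ lie in its centraliser, which is isomorphic to $\Z_p$, and so $g=h$. If $g^p=1$, then each of $g$ and $h$ is trivial or generates a conjugate of some $C_v$. The families $W[C_v]$ defined by the characters $\eta_v$ then show that $g$ and $h$ are conjugate.
\end{proof}

\section{Deformations}

In this section $u$ is a unit system for $P$ over $\OO$, and all coefficient rings have residue field $k$. Our aim is to show that $u$ is essentially determined by its values on Artin lattices.

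\subsection{Derivatives}
Let $X$ belong to $\mathcal C(R)$, let $J$ be a finite $R$-module and let $c:X\to X\otimes J[1]$ be a morphism of complexes. Adding $c$ to the differential gives a complex $X_c$ over the ring $R\oplus J$, in which $J^2=0$. Up to isomorphism it depends only on the homotopy class of $c$. We define $\tau(c)\in J$ by
\[
u(X_c)=u(X)(1+\tau(c)).
\]
If $X$ is a representation, then the $X_c$ are its deformations to $R\oplus J$.

The map $\tau$ is natural in $R$ and $J$. Applying this to the two projections and the sum map $J\oplus J\to J$ shows that it is additive. If $c$ preserves a subcomplex which is a direct summand in each degree and belongs to $\mathcal C(R)$, then $\tau(c)$ is the sum of the values of $\tau$ on the subcomplex and the quotient. Finally, for morphisms $a:Y\to X$ and $b:X\to Y\otimes J[1]$ one has
\begin{equation}\label{cyclic}
\tau(ab)=\tau(ba).
\end{equation}
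Indeed, on $X\oplus Y$ the automorphism $1+a$ conjugates $b$ into $b+ab-ba-aba$, and $\tau$ vanishes on off-diagonal terms.

\begin{lem}\label{abelian}
Let $N\subset U$ be open subgroups of $P$, with $N$ normal in $U$ and $C:=U/N$ abelian. Assume that $u_U$ is trivial on representations of rank one. Let $R_0=\OO/p^n$ and let $J$ be a finite $R_0$-module. Then the map $\tau$ attached to $u_U$ vanishes on
\[
\Ext^1_U(R_0[C],R_0[C]\otimes J)=\Hom(N,\Map(C,J)).
\]
\end{lem}

\begin{proof}
The displayed identification is Shapiro's lemma in the second variable. The group is generated by the classes $c\delta_g$, where $c\in\Hom(N,J)$ and $\delta_g$ is the characteristic function of $g\in C$.

Let $R$ be a second copy of the ring $R_0[C]$, with basis $\{[g]\}$, and let $T$ be the tautological $R$-representation of $U$ of rank one. Set $Y:=R[C]=\Ind_N^UT$ and $J':=R\otimes_{R_0}J=\bigoplus_g[g]J$. Let $a:Y\to T$ send $g$ to $[g]$. Let $b\in\Ext^1_U(T,Y\otimes J')=\Hom(N,J')$ be the class $c$.

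Then $\tau(ab)=0$, because $ab$ defines a representation of rank one. On the other hand, $ba=\sum_g[g]\,c\delta_g$. By \eqref{cyclic} and naturality we obtain $\sum_g[g]\tau(c\delta_g)=0$ in $J'$. Hence every $\tau(c\delta_g)$ vanishes.
\end{proof}

\begin{prop}\label{constant}
Assume that $u$ is trivial on Artin lattices. If $T$ is free at infinity, then $\tau$ vanishes on $\Ext^1(T,T\otimes J)$ for every $J$.
\end{prop}

\begin{proof}
First let $T=R[P/N]$. By naturality we may take $R=R_0$. The class $c\delta_g$ is induced from the subgroup $U=\langle g\rangle N$, so the claim follows from Lemmas \ref{lattice}(ii) and \ref{abelian}. It then holds for all free $R[P/N]$-modules.

In general we choose a presentation $Y_1\to Y_0\to T\to0$ by free $R[P/N]$-modules. Let $X$ be the cone of $Y_1\to Y_0$, let $M$ be the kernel of this map and let $a:X\to T$ be the natural morphism. Since $\Ext^3(T,M\otimes J)=0$, any class $c\in\Ext^1(T,T\otimes J)$ has the form $ab$ with $b:T\to X\otimes J[1]$. By \eqref{cyclic} it suffices to prove that $\tau(c')=0$ for $c'=ba:X\to X\otimes J[1]$.

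The component of $c'$ from $Y_0$ to $Y_1[1]$ defines a class $e$ in $\Ext^2(Y_0,Y_1\otimes J)$, and this group is a finite sum of copies of $H^2(N,J)$. We shall make $e$ vanish by enlarging $R$ and $J$.

Write $R$ as a quotient of $\Lambda=\OO[[s_1,\dots,s_r]]$, and embed $J$ in a finite sum $I$ of copies of the Pontryagin dual of $\Lambda$. The group $I$ is divisible, so $H^2(N,I)=0$ by Lemma \ref{facts}(i). Hence $e$ dies in a finite $\Lambda$-submodule $\tilde J$ of $I$ which contains $J$. This is a module over a finite quotient $\tilde R$ of $\Lambda$ which maps onto $R$. The map $Y_1\to Y_0$, and hence $X$, lifts to $\tilde R$. By naturality we may replace $(R,J)$ by $(\tilde R,\tilde J)$, and so assume that $e=0$.

Then $c'$ is homotopic to a morphism which preserves the subcomplex $Y_0$ of $X$. So $\tau(c')=0$ by the first case.
\end{proof}

\subsection{Stable lifting}

\begin{lem}\label{shift}
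Let $Y_0$ be a $k$-representation that is free at infinity, and let $o\in\Ext^2(Y_0,Y_0)$ have trace zero in $H^2(P,k)$. Then there are regular $k$-representations $Y_1,\dots,Y_r$, homomorphisms $a_i:Y_i\to Y_{i-1}$ and classes $b_i\in\Ext^2(Y_{i-1},Y_i)$ such that
\[
o=a_1b_1,\qquad b_ia_i=a_{i+1}b_{i+1}\quad(1\le i<r),\qquad b_ra_r=0.
\]
\end{lem}

\begin{proof}
We may assume that $n:=\dim Y_0\ge2$, since otherwise $o=0$. Let $P$ act on itself by conjugation, and write $\Map$ for locally constant functions. Consider the equivariant map
\[
t:\End(Y_0)\to\Map(P,k),\qquad t(\phi)(g)=\tr(g\phi).
\]
We first show that $t(o)=0$.

Since $H^2_+$ is right exact, $o$ comes from $H^2_+$ of the module of traceless endomorphisms. So $t(o)$ comes from a class $\xi\in H^2_+(\Map(\Omega,k))$, where $\Omega$ is the complement in $P$ of the kernel of the action on $Y_0$. By Shapiro's lemma, the restriction of $\xi$ to the conjugacy class of $g\in\Omega$ lies in $H^2(Z,k)$, where $Z$ is the centraliser of $g$. This restriction vanishes by Lemma \ref{facts}(v) and the definition of $H^2_+$. Hence $\xi$ vanishes on an invariant open and closed neighbourhood of each conjugacy class. As $\Omega$ is compact, it follows that $\xi=0$.

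We now choose a torsion-free open normal subgroup $N$ which acts trivially on $Y_0$, and is so small that $t(o)$ vanishes in $H^2(P,\Map(P/N,k))$. Set $A:=k[P/N]$, $B:=\End_P(A)$ and $E:=\Ext^2(A,A)$. The analogue of $t$ for $A$ identifies $\End(A)/[B,\End(A)]$ with $\Map(P/N,k)$. By right exactness it also identifies $E/[B,E]$ with $H^2_+(\Map(P/N,k))$.

Let $a_1:Y_1=A^n\to Y_0$ be a surjection. Since $\Ext^2(Y_0,-)$ is right exact, we can write $o=a_1b_1$. One has $\tr(g\beta a_1)=\tr(ga_1\beta)$ for all $\beta\in\Hom(Y_0,Y_1)$. So the trace of the matrix $b_1a_1\in M_n(E)$ maps to $t(o)$, and hence lies in $[B,E]$.

It follows that
\[
b_1a_1=\sum_{j=1}^dv_je_jw_j,\qquad e_j\in E,\quad v_j:A\to Y_1,\quad w_j:Y_1\to A,\quad w_jv_j=0.
\]
To see this, let $\iota_i$ and $\pi_i$ be the inclusions and projections of $A^n$. The choice $(v,w)=(\iota_i,\pi_j)$ with $i\ne j$ gives all off-diagonal entries. For $x\in B$, the choice $(v,w)=(\iota_i+\iota_jx,\,x\pi_i-\pi_j)$ gives the diagonal entries $ex$ and $-xe$ in positions $i$ and $j$. These matrices generate all those with trace in $[B,E]$.

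We next choose successively $A_j=k[P/N_j]$, with $N_j\subset N$ and projection $p_j:A_j\to A$, and a class $\tilde e_j\in\Ext^2(A,A_j)$ with $p_j\tilde e_j=e_j$. Composition with $p_j$ on the right corresponds to restriction from $N$ to $N_j$. We can therefore take $N_j$ so small that $\tilde e_iw_iv_jp_j=0$ for all $i<j$.

Set $Y_2:=\bigoplus_jA_j$, $a_2:=\sum_jv_jp_j$ and $b_2:=(\tilde e_jw_j)_j$. Then $a_2b_2=b_1a_1$, and the $(i,j)$ entry of $b_2a_2$ vanishes whenever $i\le j$. In particular $b_2a_2=a_3b_3$, where $a_3$ is the inclusion of $Y_3:=\bigoplus_{j\ge2}A_j$. The matrix $b_3a_3$ is again strictly triangular, and of smaller size. Repeating this last step completes the proof.
\end{proof}

\begin{prop}\label{lift}
Assume that $u$ is trivial on Artin lattices, and set $S(R):=u(K^f(R))$. If $R'\to R$ is surjective, then so is $S(R')\to S(R)$.
\end{prop}

\begin{proof}
We may assume that the kernel of $R'\to R$ is generated by an element $\epsilon$ which is killed by the maximal ideal. Let $T$ be an $R$-representation that is free at infinity. We must lift $u(T)$.

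We first arrange that $\delta:=\det T$ lifts to $R'$. The character $\delta$ takes the same value $\pm1$ on the generators of all the groups $C_v$. On these groups it therefore agrees with a character $\delta_0$ which is either trivial or the quadratic character of $L(\sqrt{-1})$. By Lemma \ref{free} we have $[\delta^{-1}]-[\delta_0]=[T']-[Y]$, with $T'$ free at infinity and $Y$ regular. Then $u(T')=1$ by Lemma \ref{lattice}(ii), and $\det(T\oplus T')=\delta_0\det Y$ lifts to $\OO$. We replace $T$ by $T\oplus T'$.

Let $F_0$ be obtained by lifting to $R'$ the terms and the differential $d$ of a projective resolution of $T$ of length two. Then $d^2=\epsilon o$, where $o$ represents a class in $\Ext^2(Y_0,Y_0)$ with $Y_0=T\otimes_Rk$. Comparison with the bar resolution shows that this class is, up to sign, the usual obstruction to lifting $T$. Its trace is the obstruction to lifting $\det T$, and so vanishes. Lemma \ref{shift} therefore applies.

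For $i\ge1$, let $(F_i,d)$ be a projective resolution of length two of the regular $R'$-representation which lifts $Y_i$. We represent $a_i$ and $b_i$ by maps of complexes over $k$, of degrees $0$ and $2$, and lift these to maps of graded modules over $R'$. On $X:=\bigoplus_{i=0}^rF_i[i]$ we consider the map $\partial$ of degree one whose restriction to $F_i$ is
\[
(-1)^i(d+\epsilon h_i+\epsilon a_i)+b_{i+1}.
\]
Here $a_0=0$, $b_{r+1}=0$, and the maps $h_i:F_i\to F_i$ of degree one remain to be chosen.

The components of $\partial^2$ from $F_i$ to $F_{i+1}$ and $F_{i+2}$ have degrees $3$ and $4$. They vanish because all the resolutions have length two. The component from $F_i$ to $F_{i-1}$ vanishes because $a_i$ is a map of complexes over $k$, and that to $F_{i-2}$ because $\epsilon^2=0$. The component from $F_i$ to itself is
\[
\begin{cases}
\epsilon\,(dh_0+h_0d+o-a_1b_1)&\text{if }i=0,\\
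\epsilon\,\bigl(dh_i+h_id+(-1)^i(b_ia_i-a_{i+1}b_{i+1})\bigr)&\text{if }i>0.
\end{cases}
\]
By Lemma \ref{shift} we can choose the $h_i$ so that these vanish as well.

Then $(X,\partial)$ is a bounded complex in $\mathcal C(R')$, so $u(X)\in S(R')$ by Lemma \ref{free}(ii). Its reduction to $R$ has a filtration whose graded pieces are $T$ and shifts of regular representations. Hence $u(X)$ lifts $u(T)$.
\end{proof}

\subsection{Uniqueness}

\begin{thm}\label{unique}
Assume that $u$ is trivial on Artin lattices. If $m\ge4$ and $T$ is a representation of $P$ over $\OO/p^m$, then $u(T)\equiv1$ modulo $p^{m-2}$.
\end{thm}

\begin{proof}
We first claim that $S(R)$ lies in the image of $\OO^\times$ for every $R$. Write $R$ as a quotient of $\Lambda=\OO[[s_1,\dots,s_r]]$, and set $R_n:=\Lambda/\m^n$, where $\m$ is the maximal ideal. By Proposition \ref{lift}, each element of $S(R)$ lifts to some $f\in\varprojlim_nS(R_n)\subset\Lambda^\times$. Consider the ring homomorphism $R_{n+1}\to R_n\oplus R_n$ given by $(\mathrm{id},\partial/\partial s_i)$. It maps $S(R_{n+1})$ into $S(R_n\oplus R_n)$, and this group lies in the first summand by Proposition \ref{constant}. Hence $\partial f/\partial s_i=0$ for every $i$, and $f\in\OO^\times$.

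We next make the residual representation trivial. Choose a basis $e_1,\dots,e_d$ of $T$ in which the residual action is upper unitriangular. Adjoin to $\OO$ a $d$-th root $\pi$ of a uniformiser, and extend scalars. The submodule $M$ of $T$ generated by the $\pi^je_j$ is stable under $P$ and contains $pT$. So $T':=M/p^{m-1}M$ is a representation over $\OO/p^{m-1}$, and it is trivial modulo $\pi$.

Let $Y\to T$ be a surjection from an Artin lattice, and let $Y'$ be the preimage of $M$. The lattice $Y$ has a basis consisting of lifts of the $e_j$ and of elements of the kernel. In this basis one sees that
\[
0\to Y'/p^{m-1}\to Y/p^{m-1}\oplus T'\to T/p^{m-1}\to0
\]
is exact. Since $u(Y)=u(Y')=1$, we obtain $u(T)\equiv u(T')$ modulo $p^{m-1}$.

Now set $R:=\OO/p^{m-2}$ and $\hat R:=R\times_kR$. Let $\hat T$ be the $\hat R$-representation whose two components are $T'\otimes R$ and the trivial representation. For $v\in\Sigma$ let $Z_v$ be the same module, with $P$ acting through $\eta_v$.

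We claim that $u(Z_v)=1$. Let $c\in GL_d(\OO)$ lift the action of the generator of $C_v$ on $T'$. Then $c^2\equiv1$ modulo $2^{m-1}$, so $c\,(c^2)^{-1/2}$ is an involution congruent to $c$ modulo $2^{m-2}$. Thus both components of $Z_v$ are reductions of Artin lattices, which proves the claim.

The representations $\hat T\oplus\hat R^{\,d|\Sigma|}$ and $\hat R^{\,d}\oplus\bigoplus_vZ_v$ have isomorphic restrictions to each $C_v$. By Lemma \ref{free}(iii), the element $u(\hat T)=(u(T'\otimes R),1)$ therefore belongs to $S(\hat R)$. So it comes from $\OO^\times$, and its two components are equal.
\end{proof}

\section{The description of unit systems}

\subsection{The pro-$p$ case}\label{prop-case}
Let $W$ be unramified over $\Z_p$, with Frobenius $\varphi$. We recall the theorem of Oliver and Taylor \cite[Th.\ 6.6, Th.\ 7.3]{Ol}.

Let $G$ be a finite $p$-group. We regard $\Det(W[G]^\times)$ as a group of functions on characters. There is a homomorphism $\mathcal L$ from this group to the free $W$-module on the conjugacy classes of $G$ such that
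\[
\chi(\mathcal L(\Det x))=\log\Det(x)(\chi)-p^{-1}\log\Det(\varphi x)(\psi^p\chi),
\]
where $\psi^p$ is the Adams operation. The kernel of $\mathcal L$ is the torsion subgroup, and is equal to $\mu(W)\times G^{\rm ab}$. An element lies in the image of $\mathcal L$ if and only if its projection to $W[G^{\rm ab}]$ lies in the image of the corresponding map for $G^{\rm ab}$.

\begin{prop}\label{exist}
If $u$ is a unit system for $P$ over $W$, then there is an $x\in W[[P]]^\times$ such that $u=\Det(x)$ on all Artin lattices.
\end{prop}

\begin{proof}
Let $u^\varphi$ be the unit system obtained by composing the structure map of each $W$-algebra with $\varphi$. For the character $\chi$ of a lattice we set
\[
\nu(\chi):=\log u(\chi)-p^{-1}\log u^\varphi(\psi^p\chi),
\]
and we extend $\nu$ linearly to the $\overline\Q_p$-span of these characters. The main point is to show that $\nu(f)\in W$ whenever $f$ is the characteristic function of a conjugacy class of a finite quotient of $P$.

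If $pR=0$, then $\psi^p[T]\in K(R)$ is the class of the base change of $T$ by the Frobenius map of $R$. Indeed, the two classes come from virtual representations of $GL_n$ over $\F_p$ which have the same character. Hence $u^\varphi(\psi^pT)=u(T)^p$. It follows that, if $R$ is complete and has no $p$-torsion, then
\begin{equation}\label{integral}
p^{-1}\log\bigl(u(T)^p/u^\varphi(\psi^pT)\bigr)\in R.
\end{equation}
The value of this element at a point of $R$ over $\overline\Q_p$ is $\nu$ of the corresponding character. For a family, each $\lambda\in\Hom_W(R,W)$ is a linear combination of such points. Therefore $\nu(\FF(P))\subset W$.

We also need a continuity property. Let $G$ be a finite quotient of $P$ and set $\Gamma':=1+p\Z_p$. We apply \eqref{integral} to the twists of the irreducible representations $\rho$ of $G$ by the tautological character over $W[[\Gamma']]$. This gives a bounded measure on $G\times\Gamma'$ whose integral against $\tr(\rho)\otimes\theta$ is $\nu(\tr(\rho)\cdot\theta\circ\kappa)$, for every continuous character $\theta$ of $\Gamma'$. The image of $P$ in $G\times\Gamma'$ is open and normal, and multiplication by its characteristic function preserves the span of the $\tr(\rho)\otimes\theta$. Hence $\nu$ is bounded, for the supremum norm on $P$, on the span of the functions $\tr(\rho)\cdot\theta\circ\kappa$.

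Now let $f$ be as above. By Proposition \ref{separate} there is an $f_1\in\FF(P)$ with $f_1\equiv f$ modulo $p$. The functions $f_1^{p^n}$ belong to $\FF(P)$ and converge uniformly to $f$. Together with $f$, they lie in the span just considered for a single group $G$. Hence $\nu(f)\in W$.

For each finite quotient $G$, the restriction of $\nu$ is thus an element $\nu_G$ of the target of $\mathcal L$. Its projection to $W[G^{\rm ab}]$ is $\mathcal L(u^{\rm ab})$, where $u^{\rm ab}\in W[G^{\rm ab}]^\times$ is the value of $u$ on the tautological character. So there is a unique element of $\Det(W[G]^\times)$ which has logarithm $\nu_G$ and projection $u^{\rm ab}$. By uniqueness and compactness these elements come from some $x\in W[[P]]^\times$. After dividing $u$ by $\Det(x)$, we may assume that $\nu$ vanishes on Artin characters and that $u$ is trivial in rank one.

Let $\tilde\varphi$ be an automorphism of $\overline\Q_p$ over $\Q_p$ which extends $\varphi$. For each Artin character $\chi$ we now have
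\[
\log u(\chi)=p^{-1}\tilde\varphi\bigl(\log u(\tilde\varphi^{-1}\psi^p\chi)\bigr).
\]
As $\psi^{p^j}\chi$ is a multiple of the trivial character for large $j$, it follows that $u(\chi)$ is a root of unity.

Finally we show, by induction on $[P:U]$, that each $u_U$ is trivial in rank one. Assume this for $U$, and let $N$ have index $p$ in $U$. Let $A$ be a finite abelian quotient of $N$. The value of $u_N$ on the tautological character over $W[A]$ has finite order, so it equals $\zeta g$ with $\zeta\in\mu(W)$ and $g\in A$. The character of $\Ind_N^U1$ is a sum of linear characters, so $\zeta=u_N(1)=1$.

For each homomorphism $c:A\to W/p^n$, the class $c\delta_1$ in Lemma \ref{abelian} corresponds to the deformation $\Ind_N^U(1+c)$. That lemma therefore gives $c(g)=0$. Hence $g=1$, which completes the induction. Since the irreducible representations of a finite $p$-group are monomial, $u$ is trivial on all Artin lattices.
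\end{proof}

\subsection{The general case}

\begin{thm}\label{main}
Let $p$ be any prime. Let $\G$ be the absolute Galois group of a number field or of a finite extension of $\Q_\ell$, and let $u$ be a unit system for $\G$ over $\Z_p$.
\begin{itemize}
\item[(i)] If $u$ is trivial on Artin lattices, then it is trivial on all lattices.
\item[(ii)] There is an $x\in\Z_p[[\G]]^\times$ such that $u(T)=\det(x\mid T)$ for every lattice $T$.
\end{itemize}
\end{thm}

\begin{proof}
Let $G$ be a finite quotient of $\G$. Let $W$ be generated over $\Z_p$ by the roots of unity whose order divides $|G|$ and is prime to $p$. By the induction theorem of Witt and Berman \cite[\S12.6]{Se2} and the theorem of Swan, there is an identity
\[
e\,[W]=\sum_in_i[\Ind_{H_i}^GV_i]
\]
in the Grothendieck group of $W[G]$-lattices. Here $e$ is prime to $p$, each $V_i$ is a $W[H_i]$-lattice, and $H_i=C_i\times P_i$ with $C_i$ cyclic of order prime to $p$ and $P_i$ a $p$-group.

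A representation $T$ of $G$ over a $W$-algebra restricts to $H_i$ as $\bigoplus_\psi\psi\otimes T_\psi$, where $\psi$ runs over the characters of $C_i$ and $T_\psi$ is a representation of $P_i$. Hence
\begin{equation}\label{brauer}
u(T)^e=\prod_{i,\psi}u_{i,\psi}(T_\psi)^{n_i},\qquad u_{i,\psi}(T'):=u\bigl(\Ind(V_i\otimes\psi\otimes T')\bigr).
\end{equation}
Each $u_{i,\psi}$ is a unit system over $W$ for the group $P$ of \S\ref{galois}, with $L$ the fixed field of $H_i$.

To prove (i), let $T$ be a lattice and let $m\ge4$. We apply \eqref{brauer} to $T/p^m$, after extending scalars. Each $u_{i,\psi}$ is trivial on Artin lattices, so Theorem \ref{unique} gives $u(T)^e\equiv1$ modulo $p^{m-2}$. The residual representation of $T$ is the reduction of a virtual Artin lattice \cite[\S16.1]{Se2}, so $u(T)$ is a principal unit. Hence $u(T)\equiv1$ modulo $p^{m-2}$ for every $m$, as required.

For (ii), we first show that the restriction of $u$ to the characters of $G$ lies in $\Det(\Z_p[G]^\times)$. Regard each simple $\F_p[G]$-module $M$ as a representation over its field of endomorphisms, and choose $x_0\in\Z_p[G]^\times$ with $\det(x_0\mid M)=u(M)$ for all $M$. After dividing by $\Det(x_0)$, we may assume that the values of $u$ on the characters of $G$ are principal units.

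By Proposition \ref{exist}, each $u_{i,\psi}$ is given on the characters of $P_i$ by a unit of $W[P_i]$. Since $W[H_i]=\prod_\psi W[P_i]$, equation \eqref{brauer} shows that $u^e\in\Det(W[G]^\times)$. This group is compact and $u$ is a limit of powers of $u^e$, so $u\in\Det(W[G]^\times)$. Moreover $u$ commutes with $\Gal(\overline\Q_p/\Q_p)$. Taylor's fixed point theorem \cite[Ch.\ 8]{Ta} states that the elements of $\Det(W[G]^\times)$ with this property are those of $\Det(\Z_p[G]^\times)$.

By compactness there is now an $x\in\Z_p[[\G]]^\times$ such that $u=\Det(x)$ on all Artin lattices. We conclude by applying (i) to $u/\Det(x)$.
\end{proof}

\section{Zeta isomorphisms and epsilon isomorphisms}

\subsection{Global Zeta isomorphisms}
Following \cite[\S1.4]{FK}, we call a ring $\Lambda$ \emph{adic} if $\Lambda=\varprojlim_n\Lambda/I^n$ for a two-sided ideal $I$ such that each $\Lambda/I^n$ is finite of $p$-power order. One then has $K_1(\Lambda)=\varprojlim_nK_1(\Lambda/I^n)$.

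Let $T$ be a finitely generated projective $\Lambda$-module with a continuous action of $G_\Q$ which is unramified outside a finite set $S$ containing $p$. By \cite[\S1.6, \S2.1]{FK}, the complex $R\Gamma_c(\Z[1/S],T)$ is perfect and has class zero in $K_0(\Lambda)$, and the object
\[
\Delta_\Lambda(T):=\mathbf d_\Lambda(R\Gamma_c(\Z[1/S],T))^{-1}
\]
is canonically independent of $S$.

\begin{defn}
A \emph{Zeta system} assigns to each such pair an isomorphism $\zeta_\Lambda(T):\mathbf 1_\Lambda\to\Delta_\Lambda(T)$, subject to the following conditions.
\begin{itemize}
\item[(a)] It is multiplicative on short exact sequences.
\item[(b)] It commutes with $Y\otimes_\Lambda-$, for each continuous $(\Lambda',\Lambda)$-bimodule $Y$ that is finitely generated and projective over $\Lambda'$.
\end{itemize}
A \emph{commutative Zeta system} is defined in the same way, but only for commutative rings, and with (b) required only for ring homomorphisms.

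A system of either kind is \emph{motivic} if it has the following property. For every $K$-motive $M$, every place $\lambda$ of $K$ above $p$ and every stable lattice $T$ in $M_\lambda$, the base change of $\zeta_{\OO_\lambda}(T)$ to $K_\lambda$ is the isomorphism $\vartheta_\lambda\circ\zeta_K(M)_{K_\lambda}$ defined by the leading term $L_K^*(M)$, as in \cite[\S4.3]{BV}.
\end{defn}

The last condition includes the conjectures that are needed to define $\zeta_K(M)$ and $\vartheta_\lambda$. The first of the following statements is \cite[Conj.\ 3.2.2]{Ka} for open subschemes of $\mathrm{Spec}\,\Z[1/p]$, in the normalisation of \cite{FK}. The second is \cite[Conj.\ 2.3.2]{FK}; its solution is unique if it exists, by \cite[\S2.3.5]{FK}.

\begin{conj}[Kato]\label{kato}
There is a motivic commutative Zeta system.
\end{conj}

\begin{conj}[Fukaya--Kato]\label{fk}
There is a motivic Zeta system.
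\end{conj}

\begin{thm}\label{global}
Let $p$ be any prime. For each commutative Zeta system there is a Zeta system which agrees with it on all lattices. In particular, Conjectures \ref{kato} and \ref{fk} are equivalent.
\end{thm}

\begin{proof}
We first construct an auxiliary Zeta system $z$. Here we use the observation of \cite{HK} and \cite[\S2.3]{FK} that such a system is determined by its values on group rings.

For a finite quotient $G$ of $G_\Q$, let $g\in G_\Q$ act on $A=(\Z/p^n)[G]$ as right multiplication by $g^{-1}$. The set of isomorphisms $\mathbf 1_A\to\Delta_A(A)$ is finite and non-empty. We can therefore choose such isomorphisms $z_A$ compatibly for all $n$ and $G$.

If $\Lambda$ is finite, then $T$ is a $(\Lambda,A)$-bimodule for all sufficiently large $A$, via $t\cdot g=g^{-1}t$, and $T=T\otimes_AA$ as a Galois module. We set $z_\Lambda(T):=T\otimes_Az_A$, and define $z_\Lambda(T)$ for general $\Lambda$ by passing to the limit. Conditions (a) and (b) hold because these tensor products are exact and associative in $T$.

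Now let $\zeta$ be a commutative Zeta system. For a coefficient ring $R$, the isomorphisms $\zeta_R(T)$ and $z_R(T)$ differ by an element $u(T)$ of $K_1(R)=R^\times$. By (a) and (b), $u$ is a unit system for $G_\Q$. Choose $x$ as in Theorem \ref{main}(ii).

For any pair $(\Lambda,T)$, the element $x$ acts on $T$ as a $\Lambda$-linear automorphism. Its class $[T,x]\in K_1(\Lambda)$ is multiplicative on exact sequences and commutes with $Y\otimes_\Lambda-$. Hence $[T,x]\cdot z_\Lambda(T)$ is a Zeta system. It agrees with $\zeta$ on all lattices, so it is motivic if $\zeta$ is. The converse implication is immediate.
\end{proof}

\begin{cor}\label{etnc}\
\begin{itemize}
\item[(i)] If Conjecture \ref{kato} holds for $p$, then the Zeta isomorphism predicted in \cite[Conj.\ 4.1]{BV} exists for every motive and every finitely ramified $p$-adic Lie extension of $\Q$.
\item[(ii)] If Conjecture \ref{kato} holds for every $p$, then the equivariant Tamagawa number conjecture holds for the pair $(M_E,\Z[\Gal(E/F)])$, for every Galois extension of number fields $E/F$ and every motive $M$ over $F$. In particular, Chinburg's third conjecture holds for $E/F$.
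\end{itemize}
\end{cor}

\begin{proof}
For (i) we evaluate the system of Theorem \ref{global} at $\Lambda(G)\otimes_{\Z_p}T$, where $G$ is the Galois group of the extension and $T$ is a lattice in the $p$-adic realisation of the motive. The interpolation property follows from (b).

For (ii) we evaluate it at the representation induced from $\Z_p[\Gal(E/F)]\otimes_{\Z_p}T$. As is recalled in \cite[\S4.3]{BV}, this gives the $p$-part of \cite[Conj.\ 4]{BF}. We thus obtain every $p$-part, including that at $p=2$. The case $M=h^0(\mathrm{Spec}\,F)$ implies Chinburg's conjecture by \cite{Bu}.
\end{proof}

\begin{remark}
The proof uses Conjecture \ref{kato} for representations of arbitrary rank and with arbitrary finite ramification. We do not claim that the validity of \cite[Conj.\ 4]{BF} for abelian extensions alone would suffice.
\end{remark}

\subsection{Local epsilon isomorphisms}
Let $\tilde W$ be the ring of Witt vectors of $\overline\F_p$, with Frobenius $\varphi$, and set $\tilde\Lambda:=\tilde W\hat\otimes_{\Z_p}\Lambda$. We fix a generator of $\Z_p(1)$, and a Frobenius element $\phi\in G_{\Q_p}$ which acts trivially on $\mu_{p^\infty}$.

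By an \emph{epsilon system} we mean a collection of isomorphisms
\[
\epsilon_\Lambda(T):\mathbf 1_{\tilde\Lambda}\to\bigl(\mathbf d_\Lambda(R\Gamma(\Q_p,T))\,\mathbf d_\Lambda(T)\bigr)_{\tilde\Lambda},
\]
one for each representation $T$ of $G_{\Q_p}$ over an adic ring, with the following properties taken from \cite[Conj.\ 3.4.3]{FK}. It satisfies (a) and (b). One has $\varphi(\epsilon_\Lambda(T))=[T,\phi]^{-1}\epsilon_\Lambda(T)$. And on each lattice in a de Rham representation it induces the isomorphism recalled in \cite[\S6.1]{BV}. \emph{Commutative epsilon systems} are defined as before.

\begin{thm}\label{local}
Let $p$ be any prime. An epsilon system exists if and only if a commutative epsilon system exists.
\end{thm}

\begin{proof}
By the local Euler characteristic formula, $R\Gamma(\Q_p,T)\oplus T$ has class zero in $K_0(\Lambda)$. As in the proof of Theorem \ref{global}, we obtain trivialisations $z_\Lambda(T)$ of its determinant which are defined over $\Lambda$ and satisfy (a) and (b).

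Let $\Phi$ be the closed subgroup generated by $\phi$. By Lang's theorem, the equation $\varphi(y)=\phi^{-1}y$ has a finite and non-zero number of unit solutions in $(\tilde W/p^n)[C]$, for each $n$ and each finite quotient $C$ of $\Phi$. It therefore has a solution $y\in\tilde W[[\Phi]]^\times$. The isomorphisms $z'_\Lambda(T):=[T,y]\cdot z_\Lambda(T)$ satisfy (a), (b) and the condition involving $\varphi$.

Let $\epsilon$ be a commutative epsilon system. For each coefficient ring $R$, the quotient $\epsilon_R(T)/z'_R(T)$ lies in $(\tilde R^\times)^{\varphi=1}=R^\times$. These quotients form a unit system for $G_{\Q_p}$. If $x$ is as in Theorem \ref{main}(ii), then $[T,x]\cdot z'_\Lambda(T)$ agrees with $\epsilon$ on all lattices, and so is an epsilon system. The converse is immediate.
\end{proof}

\begin{remark}
The $p$-adic $L$-functions of \cite[\S4]{FK} are constructed from a Zeta isomorphism and an epsilon isomorphism over $\Lambda(G)$. By Theorems \ref{global} and \ref{local}, they exist for every finitely ramified $p$-adic Lie extension as soon as the two commutative conjectures hold. In particular, the non-commutative existence hypotheses in the leading term formula of \cite[Th.\ 6.7]{BV} can be replaced by commutative ones.
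\end{remark}

\end{document}
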